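# Existence of the propagated action potential in the Hodgkin–Huxley equations

Claude

*Autonomous unpublished manuscript*

## Abstract

Hodgkin and Huxley identified the nerve impulse with a traveling pulse of their cable equations, and found this pulse numerically. The classical existence proofs concern modified equations, in which the recovery variables are slowed down by an unspecified small parameter. We prove that a traveling pulse exists for the unmodified equations, with the conductances and rate functions of 1952 at their reference temperature of 6.3 °C.

The proof is a shooting argument in the wave speed. It follows the unstable manifold of the rest state along a chain of barriers, which play the role of faces of isolating segments. All the conditions to be checked are inequalities between elementary functions. No differential equation is integrated numerically.

## 1 Introduction

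### 1.1 Background

Existence theorems for nerve pulses usually perturb a singular orbit of a fast-slow system, and they hold when a parameter $\epsilon$ is small enough. Such a theorem says nothing about the value of $\epsilon$ in the actual model. For the FitzHugh–Nagumo simplification, Czechowski [4] obtained pulses for the explicit range $\epsilon\in(0,5\times10^{-5}]$, using isolating segments and rigorous integration.

We treat the original model [8]. Its traveling wave equation is five-dimensional, and the physical value of the "small" parameter is $1$.

### 1.2 Main results

#### The Hodgkin–Huxley model

Let $V$ be the depolarization in mV, let time be measured in ms, and let $d>0$. The equations are
$$\partial_tV=d\,\partial_\xi^2V+F,\qquad \partial_tq=a_q(V,q):=\alpha_q(V)(1-q)-\beta_q(V)q,\quad q\in\{m,h,n\}.\tag{1.1}$$
The net inward current is $F=J-O$, where
$$J=120\,m^3h\,(115-V),\qquad O=36\,n^4(V+12)+0.3\,(V-V_L).$$
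The rate functions are
$$\alpha_m=\frac{0.1(25-V)}{e^{(25-V)/10}-1},\qquad \alpha_h=0.07e^{-V/20},\qquad \alpha_n=\frac{0.01(10-V)}{e^{(10-V)/10}-1},$$
$$\beta_m=4e^{-V/18},\qquad \beta_h=\frac1{e^{(30-V)/10}+1},\qquad \beta_n=0.125e^{-V/80}.$$
As prescribed in [8], $V_L$ is the value which makes $V=0$ the resting potential. This gives $V_L=10.5989\ldots$ (the figure printed in [8] is $10.613$).

A wave depending only on $t+\xi/\theta$ solves
$$V''=\kappa\,(V'-F),\qquad q'=a_q(V,q),\quad q\in\{m,h,n\},\tag{1.2}$$
with $\kappa=\theta^2/d$.

**Theorem 1.1.** *There exists $\kappa>2$ for which (1.2) has an orbit homoclinic to the rest state. Hence (1.1) has a traveling pulse. Along this orbit $V$ increases strictly from $0$ to a value in $(60,115)$ and exceeds $50$ on exactly one interval. It then decreases strictly from $50$ to $2$, and afterwards stays in $(-12,2)$.*

For the axon of [8], the bound $\kappa>2$ means a speed above $8.1$ m/s.

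#### Outline of the proof of Theorem 1.1

For large $\kappa$ the unstable manifold of the rest state escapes upward. We lower $\kappa$ while keeping $V'$ above an explicit barrier, and reach a solution that peaks at exactly $V=60$. This solution falls monotonically to $V=-12$.

We then take the supremum of those $\kappa$ for which the solution makes a single spike and reaches $-12$ while $V'$ stays below a second barrier. We show that the limiting solution cannot touch any barrier. It therefore stays in $-12<V<2$ forever after its spike, and a Lyapunov function brings it to rest.

Two devices replace the separation of time scales. First, a tangency with a barrier in the $(V,V')$-plane prescribes $F$ and bounds $F'$, so it can be excluded by an inequality at one point. Second, during the spike all three gates are controlled by a single clock.

#### Related works

Hastings [6] and Carpenter [2] proved the existence of pulses for systems of Hodgkin–Huxley type in which the equations for $h$ and $n$ carry a sufficiently small factor. Carpenter also accelerates $m$. For the unmodified equations there are computations [8, 3] and formal approximations [10], but we know of no earlier proof.

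For the FitzHugh–Nagumo system, computer assisted proofs cover explicit ranges of $\epsilon$ [4, 5, 9] and the single value $\epsilon=0.01$ [1].

The idea of shooting with a set defined by the shape of the profile, and excluding degenerate critical points on its boundary, is due to Hastings; see [7]. Barriers without internal tangencies go back to Ważewski and underlie the isolating segments of [4]. The function in Lemma 3.2 is a storage function of the kind used for passive systems.

### 1.3 Organization of the paper

Section 2 collects the tools. Section 3 follows the pulse through its phases and ends with the proof of Theorem 1.1. Section 4 lists open problems.

### 1.4 Notation

Put $k_q=\alpha_q+\beta_q$, $q_\infty=\alpha_q/k_q$ and $q_0=q_\infty(0)$. Thus $m_0\approx0.05293$, $h_0\approx0.59612$ and $n_0\approx0.31768$. The functions $a_m,a_n$ increase with $V$, and $a_h$ decreases. We write
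$$g_{Na}=120m^3h,\quad g_K=36n^4,\quad U=g_K(V+12),\quad \nu=3m'/m,\quad A(V)=a_m(V,m_0).$$
The total conductance at rest is $g_0=0.6772\ldots$. The values of $J$ and $O$ at $q=q_\infty(V)$ are $J_\infty(V)$ and $O_\infty(V)$. We write $F_v$ for $F$ with $V$ replaced by $v$ and the gates unchanged; it decreases with $v$.

Decimal bounds are rounded in the safe direction. Throughout, $\kappa\ge2$.

## 2 Tools

### 2.1 Barriers

Along solutions of (1.2),
$$F'=J\Big(\nu+\frac{\alpha_h}{h}-k_h\Big)+4U\Big(k_n-\frac{\alpha_n}{n}\Big)-(g_{Na}+g_K+0.3)V'.\tag{2.1}$$

**Lemma 2.1.** *Let $B$ be a $C^2$ function of $V$, and put $B_2=BB'$, $B_3=BB_2'$. At a time when $V'-B(V)$ has a local minimum equal to $0$,*
$$F=B-B_2/\kappa,\qquad F'\le B_2-B_3/\kappa .$$
*At a local maximum equal to $0$ the inequality is reversed.*

*Proof.* At the minimum $V''=B_2$ and $V'''\ge B_3$. Now use $F=V'-V''/\kappa$. ∎

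**Lemma 2.2.** *If $V$ is bounded on a half-line $[t,\infty)$, then $\inf F\le V'\le\sup F$ there. In particular $\sup F\ge0$.*

*Proof.* Otherwise $|V'|$ grows exponentially, by (1.2). ∎

### 2.2 Bounds for the rate functions

We use the following inequalities between explicit functions of one variable. The brackets give the extreme value of the relevant function or ratio, and its approximate location.

- **(E1)** On $[-12,115]$:
  - $k_m\ge1.99$ [$1.994$ at $26$], and $k_m$ decreases for $V\le25$;
  - $\alpha_h\le k_m/60$ [$0.01659$ at $-1.5$].
- **(E2)** On $[-12,115]$:
  - $3k_n-k_h\ge0.37$ [$0.375$ at $-12$];
  - $0.75\beta_n-0.25\alpha_n\le0.204\,\alpha_h^{1/3}$ [$0.2028$ at $-12$].
- **(E3)** On $[-12,115]$: $a_n(V,n)+a_h(V,1.07-n)<0$ for $n=0.173$ and $n=0.973$ [$-0.0025$ at $-12$].
- **(E4)** On $[0,60]$: $A$ is convex and $A\le V(0.0264+0.00051V)$ [tightest at the two ends].
- **(E5)** On $[0,115]$:
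  - $a_n(V,n_0)\le0.118A$ [$0.1172$ at $16$];
  - $-a_h(V,h_0)/h_0\le0.43A$ [$0.422$ at $32$].
- **(E6)** On $[35,115]$: $a_n(V,0.48)\ge0.06A$ [$0.0623$ at $115$].
- **(E7)** On $[2,50]$: $J_\infty\le2.2V+19$ [ratio $0.94$ at $27$].

A few further bounds of this kind are stated where they are used. All six rates are monotone and log-concave. They are also convex, except $\beta_h$, which changes convexity at $30$. Chords and tangents therefore reduce these bounds to finitely many evaluations.

### 2.3 Bounds for the gates

Consider a solution that tends to rest as $t\to-\infty$.

**Lemma 2.3.** *As long as $-12\le V\le115$,*
$$h+n\le1.07,\qquad h\ge4(0.75-n)^3 .\tag{2.2}$$

*Proof.* Both inequalities are strict at rest. We have $h\le h_\infty(-12)<0.897$ and $n\le n_\infty(115)<0.973$. On the corresponding part of the line $h+n=1.07$, the derivative $(h+n)'$ is affine in $n$, and it is negative by (E3).

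Let $w=0.75-n$ and $h=4w^3$. By (E2) and the inequality of arithmetic and geometric means,
$$\Big(\ln\frac h{w^3}\Big)'\ge\frac{\alpha_h}{4w^3}+0.185+0.185-\frac{3\cdot0.204\,\alpha_h^{1/3}}{w}>0.\qquad∎$$

Define the *clock*
$$X(t)=\int_{-\infty}^tA(V)\,dt.$$
As long as $0<V\le115$ we have $m\ge m_0$, $h\le h_0$ and $n\ge n_0$. Then (E5) gives $h'/h\ge-0.43A$ and $n'\le0.173(1-n)A$, and also $4n'/n\le1.49A$. Hence
$$h\ge h_0e^{-0.43X},\qquad 1-n\ge(1-n_0)e^{-0.173X}.\tag{2.3}$$
Since $m'=A-k_m(m-m_0)$, we also have
$$\frac{dm}{dX}=\frac{m_\infty(V)-m}{m_\infty(V)-m_0}.\tag{2.4}$$
The right-hand side increases with $V$.

## 3 Traveling waves in the Hodgkin–Huxley model

### 3.1 Estimates near the rest state

We have the identities
$$-F=g_0V+\sum_qe_q(q-q_0),\qquad q'=b_qV-k_q(q-q_0),$$
where $b_q=a_q(V,q_0)/V$ and
$$e_m=-120h_0(115-V)\frac{m^3-m_0^3}{m-m_0},\quad e_h=-120m^3(115-V),\quad e_n=36(V+12)\frac{n^4-n_0^4}{n-n_0}.$$

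**Lemma 3.1.** *The rest state is hyperbolic. It has exactly one unstable eigenvalue $\lambda$, and $\lambda>\kappa$. For large $\kappa$, the branch of the unstable manifold that starts with $V>0$ satisfies $V'\ge\kappa V/2$ until $V=115$.*

*Proof.* The characteristic equation is
$$s^2/\kappa-s=Y(s):=g_0+\sum_q \frac{e_qb_q}{s+k_q},$$
with coefficients taken at rest. Here $e_hb_h$ and $e_nb_n$ are positive, and $-0.44<e_mb_m/k_m<0$. So $\operatorname{Re}Y>0$ for $\operatorname{Re}s\ge0$, and there are no imaginary roots. This remains true while the $b_q$ are scaled to zero. Thus there is exactly one unstable root, and $Y(\lambda)>0$ gives $\lambda>\kappa$.

While $V$ increases we have $m\le m_\infty(V)$, so $F\le cV$ with $c$ independent of $\kappa$. The ratio $r=V'/V$ satisfies
$$r'=\kappa r-r^2-\kappa F/V,\qquad r(-\infty)=\lambda.\tag{3.1}$$
It cannot fall to $\kappa/2$ if $\kappa>4c$. ∎

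From now on *the solution* means this branch. After a choice of time shift it depends continuously on $\kappa$. Moreover $V'/V\to\lambda$ as $t\to-\infty$, locally uniformly in $\kappa$.

**Lemma 3.2.** *If $-12\le V\le2$ for all large $t$, then the solution tends to rest.*

*Proof.* By Lemma 2.2 the $\omega$-limit set $\Omega$ is compact. On it $m\le0.06682$ and $n\le0.3488$. At a minimum of $V$ on $\Omega$ we have $F\le0$, hence $O\ge0$, hence $V>-4$. So $n\ge0.2585$ on $\Omega$.

Put $(\sigma_m,\sigma_h,\sigma_n)=(3300,530,20000)$ and
$$G=VV'/\kappa-\tfrac12V^2-\tfrac12\sum_q\sigma_q(q-q_0)^2 .$$
Then
$$G'=V'^2/\kappa+g_0V^2+\sum_q\big[(e_q-\sigma_qb_q)V(q-q_0)+\sigma_qk_q(q-q_0)^2\big].$$
This form is positive definite if $\sum_qL_q<g_0$, where $L_q=(e_q-\sigma_qb_q)^2/(4\sigma_qk_q)$.

On $\Omega$ we have $-0.0043\le b_h\le-0.0038$ and $-4.27\le e_h\le0$, so $L_h\le0.022$. Also $0<b_m\le0.0267$. The remaining bounds are:

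| $V$ | $-e_m\le$ | $L_m\le$ | $e_n$ | $\sigma_nb_n$ | $L_n\le$ |
|---|---|---|---|---|---|
| $[-4,0]$ | 92 | 0.583 | $[27.8,64.1]$ | $[52,56.2]$ | 0.058 |
| $[0,2]$ | 88.9 | 0.620 | $[41.7,74.8]$ | $[56,58.2]$ | 0.025 |

In both cases $\sum L_q<0.67<g_0$. So every orbit in $\Omega$ tends to rest in both time directions, and $G$ vanishes identically on it. Thus $\Omega$ is the rest point. ∎

### 3.2 The upstroke

For $0\le V\le60$ put
$$y=(V/60)^4,\qquad\tau=\sqrt{1-y},\qquad P(V)=2V\tau .$$
Since $\lambda>2$, we have $V'>P(V)$ near $t=-\infty$.

**Lemma 3.3.** *As long as $V'\ge P(V)$, the following hold.*

1. *$X\le\bar X(V):=\int_0^V\frac{0.0264+0.00051v}{2\tau(v)}\,dv$.*
2. *$m-m_0\le A/(k_m+2\tau)$ for $V\le25$.*
3. *$m-m_0\ge0.318X$ for $V\le35$.*

*Proof.* Part 1 follows from (E4).

By convexity $VA'\ge A$. For a constant $c>0$, the function $u=m-m_0-cA$ therefore satisfies
$$u'\le-k_mu+A\,\big(1-c(k_m+2\tau)\big).$$
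So $u\le0$ as long as $c(k_m+2\tau)\ge1$. This gives part 2, and also $m-m_0\le A/3.87$ for $V\le35$.

In both ranges $k_m(m-m_0)\le0.682A$. Hence $m'\ge0.318A$, which gives part 3. ∎

Insert $\bar X$ into (2.3). This gives bounds $n\le\bar n(V)$, $O\le\bar O(V)$ and $J\ge w(V)m^3$, listed in the left half of Table 1. The right half is used in the next proof. It refers to the interval $[a,b]$ from the previous row to the current one.

**Table 1.**

| $V$ | $\bar X$ | $\bar n$ | $\bar O$ | $w$ | $[J_-,J_+]$ | $c$ | $\min H$ | $R$ |
|---|---|---|---|---|---|---|---|---|
| 20 | 0.316 | 0.3540 | 21.0 | 5931 | | | | |
| 22 | 0.353 | 0.3582 | 23.6 | 5715 | [15, 68] | 2.78 | 73 | 37 |
| 25 | 0.412 | 0.3647 | 27.9 | 5392 | [17, 78] | 2.93 | 118 | 58 |
| 30 | 0.515 | 0.3759 | 36.1 | 4871 | [21, 95] | 3.19 | 186 | 120 |
| 35 | 0.628 | 0.3880 | 45.7 | 4368 | [30, 112] | 3.45 | 315 | 226 |
| 40 | 0.751 | 0.4009 | 57.2 | 3883 | [44, 129] | 3.69 | 482 | 389 |
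| 45 | 0.891 | 0.4152 | 71.4 | 3412 | [66, 146] | 3.89 | 698 | 608 |
| 50 | 1.054 | 0.4315 | 89.2 | 2954 | [101, 206] | 4.03 | 950 | 837 |
| 55 | 1.263 | 0.4517 | 113.8 | 2493 | [94, 297] | 4.13 | 1055 | 986 |
| 58 | 1.447 | 0.4688 | 136.0 | 2188 | [79, 366] | 3.99 | 1154 | 987 |
| 60 | 1.760 | 0.4968 | 172.8 | 1845 | [39, 423] | 3.71 | 885 | 660 |

We say that the solution *rises* if $V'\ge P(V)$ until $V$ reaches $60$.

**Lemma 3.4.** *A rising solution satisfies $V'>P(V)$ before $V$ reaches $60$.*

*Proof.* Suppose that equality holds at some time. Apply Lemma 2.1 with $B_2=4V(1-3y)$ and $B_3=8V\tau(1-15y)$.

Since $\kappa\ge2$, the value $F$ lies between $P$ and $2V(\tau-1+3y)$. In particular $F\ge0$. Using $1-3y-\tau\le-2y$, we also get
$$F'-2F\le4Vy\,(15\tau-4)_+ .\tag{3.2}$$
On the other hand, (2.1) and $P\le2V$ give
$$F'-2F\ge J\Big(\nu-\beta_h-2-\frac P{115-V}\Big)-144(V+12)n^3n'+24g_K-6.36 .\tag{3.3}$$
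Note that $J\ge O\ge O|_{n=n_0}\ge1.22+0.666V$. We obtain a contradiction in each of three ranges.

*Range $V\le6$.* Here $m\le m_0+0.0053V$, so $J\le13800\,h_0(m_0+0.0053V)^3$. This convex function equals $O|_{n=n_0}$ at $V=0$ and is smaller at $V=6$. Hence $F<0$.

*Range $6\le V\le20$.* Lemma 3.3 gives
$$\nu\ge\frac{6\tau A}{m_0(k_m+2\tau)+A}\ge1.32+0.15V\qquad[\text{tightest at }6:\ 2.246>2.22].$$
By convexity $\beta_h+230/(115-V)\le1.99+0.035V$.

Replace $n'$ in (3.3) by its upper bound $0.0039V$. The sum of the last three terms then increases with $n$, so it is at least $2.43-0.0181V(V+12)$. The right side of (3.2) is at most $0.00136V^3$. Together these give
$$(0.115V-0.67)(1.22+0.666V)+2.43-0.0181V(V+12)-0.00136V^3\le0 .$$
But this cubic increases on $[6,20]$ and exceeds $0.28$ at $6$.

*Range $20\le V<60$.* Let $V$ lie in an interval $[a,b]$ of Table 1. The bounds on $F$ and $O$ put $J$ in $[J_-,J_+]$, and $\beta_h+2+P/(115-V)\le c$. Since $m\le(J/w(b))^{1/3}$, the first term on the right of (3.3) is at least
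$$H(J)=J\Big(3\alpha_m(a)\big(w(b)/J\big)^{1/3}-3k_m(a)-c\Big).$$
The function $H$ is concave, so its minimum is attained at $J_-$ or $J_+$.

As $24g_K>6.36$, inequalities (3.2) and (3.3) require
$$H(J)\le4b\max_{[a,b]}y(15\tau-4)+24.92\,(b+12)\,\bar n^3(1-\bar n)A(b)\le R .$$
Here $y(15\tau-4)$ is unimodal, with maximum below $3.335$ at $V\approx51.6$. In every row of Table 1, however, $\min H>R$. ∎

**Lemma 3.5.** *For $\kappa=2$ the solution does not rise.*

*Proof.* Suppose that it does. For $V\le20$, Lemma 3.3 and (2.3) show that $g_{Na}$ exceeds its rest value by at least $0.0106(17.5X+90X^2)$. Similarly, $g_K$ exceeds its rest value by at most $0.3667(1.49X+X^2)$. Since $115-V\ge95$ and $V+12\le32$, it follows that $F\ge-g_0V$.

By (3.1), $V'\le2.54V$ on this range. On $[0,20]$ we have
$$\alpha_m>0.0079V(k_m+2.54)\qquad[\text{ratio }0.00795\text{ at }13.5].$$
Hence $m\ge0.0079V$.

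Beyond $V=20$ we have $V'\le2V+10.8$ as long as $F\ge0$. Let $M(V)$ be piecewise linear, with $M(20)=0.158$, slope $0.0086$ on $[20,25]$ and slope $0.0098$ on $[25,45]$. It satisfies
$$a_m(V,M)>M'\,(2V+10.8).$$
[The tightest points are $20$ and $25$, with $0.4409>0.4369$ and $0.5985>0.5959$.] So $m\ge M(V)$ as long as $F\ge0$.

Conversely, $m\ge M$ implies $F>0$. On $[20,25]$ we have
$$J\ge21.2\big(1+0.16(V-20)\big)>21+1.4(V-20)\ge\bar O.$$
On the following intervals of Table 1, $w(b)M(a)^3>\bar O(b)$. Thus $F>0$ and $m\ge M$ up to $V=45$.

Summing over five intervals of length $5$, we get
$$\int_{20}^{45}F\,dV\ge\sum\Big(w(b)\int_a^bM^3\,dV-5\bar O(b)\Big)\ge2440-1192 .$$
Now $d(V'^2)/dV=4(V'-F)$. So at $V=45$,
$$V'^2\le100.8^2-4\cdot1248<5200<P(45)^2,$$
a contradiction. ∎

**Corollary 3.6.** *There is $\kappa_1>2$ such that the solution rises for every $\kappa\ge\kappa_1$. It reaches $60$ with $V'=0$ if $\kappa=\kappa_1$, and with $V'>0$ if $\kappa>\kappa_1$.*

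*Proof.* Consider the set of $\kappa\ge2$ for which $V'>P(V)$ up to and including $V=60$. It is open, it contains all large $\kappa$ by Lemma 3.1, and it omits $2$. Let $(\kappa_1,\infty)$ be its unbounded component.

Since $1/P$ is integrable near $60$, the solution for $\kappa_1$ rises, by continuity. So $\kappa_1>2$. By Lemma 3.4, the strict inequality can fail for $\kappa_1$ only at $V=60$. ∎

### 3.3 The top of the spike

In this subsection the solution rises, $V\le115$, and $V'$ has a first zero $t_p$. Then $V(t_p)\ge60$ and $F_{60}(t_p)\ge F(t_p)\ge0$.

By Lemma 3.3 and (2.4), until $V$ returns to $35$ we have
$$m\ge0.734-0.485\,e^{-(X-0.63)/0.682}\qquad\text{for }X\ge0.63 .\tag{3.4}$$

**Lemma 3.7.** *After $t_p$ and until $V$ returns to $35$, we have $F_{60}>0$ if $X\le3.1$, and $F_{50}>0$ if $X\le3.55$.*

*Proof.* While $m\le0.5$, (2.4) gives $\nu\ge2.06A>(0.43+1.49)A$. So the ratio of $J$ to $O$, both evaluated at voltage $60$, increases strictly. This gives $F_{60}>0$.

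Once $m\ge0.5$ it remains so, and by (3.4) this happens before $X=1.13$. The lower bound for $g_{Na}$ given by (2.3) and (3.4) is log-concave in $X$. It therefore suffices to use these values:

| $X$ | 1.13 | 2 | 3.1 | 3.55 |
|---|---|---|---|---|
| $g_{Na}\ge$ | 5.4 | 9 | 7 | 5.9 |
| $g_K\le$ | 2.6 | 2.6 | 4.7 | 5.71 |

The column $X=1.13$ also covers $m\ge0.5$ with $X\le1.13$. Now use
$$F_{60}\ge55g_{Na}-72g_K-14.9,\qquad F_{50}\ge65g_{Na}-62g_K-11.9.\qquad∎$$

**Lemma 3.8.** *Suppose that $X\le3.1$ when $V$ first returns to $35$. Then $V'<0$ after the preceding passage through $60$, until $V$ reaches $-12$ in finite time. The hypothesis holds for $\kappa=\kappa_1$.*

*Proof.* We have $(V-V'/\kappa)'=F$. After the passage through $60$, and as long as $F\ge0$, it follows that
$$V'\le-\kappa(60-V).\tag{3.5}$$
By Lemma 3.7 this holds down to $V=35$. At that point $\rho:=g_{Na}/(g_K+0.2)\ge1.3$, because $F_{60}>0$.

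On $[20,35]$ we have $-\rho'/\rho\le3\beta_m+\beta_h+1.49A\le5.6$. As long as (3.5) holds, the time since $V=35$ is at most $\frac12\ln\frac{60-V}{25}$. Hence
$$\rho\ge1.3\Big(\frac{25}{60-V}\Big)^{2.8}>\frac{V+12}{115-V},$$
which implies $F>0$.

So (3.5) holds down to $V=20$, where $X\le3.45$ and $n\le0.625$. As $n_\infty(20)<0.625$, this bound on $n$ persists while $V\le20$. It gives $-F\le5.6(V+12)$.

The function $Z=V'+1.25\kappa(V+12)$ is nonpositive at $V=20$, and
$$Z'\le2.25\kappa Z-\kappa(2.8125\kappa-5.6)(V+12).$$
Thus $Z$ becomes negative and decreases until $V=-12$. This proves the first assertion.

Let $\kappa=\kappa_1$. Then $V(t_p)=60$ and $X(t_p)\le1.76$. Also $V''(t_p)<0$, since $V'\ge P(V)$ before $t_p$. So $V$ decreases and (3.5) holds while $V\ge35$ and $X\le3.1$.

While $V\ge45$, (2.4) and (3.4) give
$$m\ge0.875-0.473e^{-(X-0.891)/0.823}\qquad\text{for }X\ge0.891.$$
For $1.76\le X\le2.6$ it follows that $g_{Na}\ge12$ and $g_K\le3.67$. Hence $F\ge380$ and $V''\le-760$. So $V$ reaches $45$ at most $0.2$ time units after $X=1.76$. At that moment $X\le1.76+0.2A(60)<2.45$.

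By (3.5), the fall from $45$ to $35$ adds at most $\frac12A(45)\ln\frac53<0.56$ to $X$. The total is less than $3.1$. ∎

Let $t_\uparrow$ be the first time at which $V=50$. We call a rising solution *admissible up to $t_1$* if there is $t_\downarrow\in(t_\uparrow,t_1]$ such that:

- $50\le V\le115$ on $[t_\uparrow,t_\downarrow]$, and $V(t_\downarrow)=50$;
- $V$ is nonincreasing on $[t_\downarrow,t_1]$, and $V(t_1)\ge2$.

**Lemma 3.9.** *Let the solution be admissible up to $t_1$, with $V'(t_1)=0$ and $F(t_1)\le0$. Then at $t_1$:*

1. *$n\ge\min(0.48,n_\infty(V))$;*
2. *either $m\ge m_\infty(V)$, or $V\ge34$ and $m\ge\max(0.72,\,m_\infty(V)-0.025)$.*

*Proof.* Put $v=V(t_1)$. If $v\ge35$, then $X(t_1)>3.55$ by Lemma 3.7. If $v<35$, then $X>3.1$ at the return to $35$, by Lemma 3.8.

In both cases $V\ge35$ while $0.63\le X\le3.1$. During that period (E6) gives $n'\ge0.115(1-n)A$ whenever $n\le0.48$. So at $X=3.1$ we have $n\ge0.48$, and also $m\ge0.72$ by (3.4). From then until $t_1$ we have $V\ge v$.

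This proves part 1 and the bound $m\ge\min(0.72,m_\infty(v))$. Part 2 follows for $v<35$, since $m_\infty(34)<0.72$ and $m_\infty(35)<0.735$.

For $v\ge35$, start at $X=1.06$, where $m\ge0.475$ and $V$ has passed $50$. By (2.4), at $t_1$,
$$m_\infty(v)-m\le0.442\,e^{-2.49/0.864}<0.025.\qquad∎$$

By (2.2), $h\le0.025$ implies $n\ge0.5657$ and $g_K\ge3.68$. Therefore
$$F\le-40\qquad\text{if }h\le0.025\text{ and }50\le V\le115.\tag{3.6}$$

**Lemma 3.10.** *Let the solution be admissible up to $t_1$, and let $V$ have a local minimum equal to $50$ at $t_1$. Then $V$ increases beyond $115$.*

*Proof.* By analyticity, $V'>0$ just after $t_1$. It suffices to show that $F<0$ for as long as $V'\ge0$ afterwards.

Put $s=t-t_1$ and $u=V-50$. For $V\ge50$ we have $m_\infty'\le0.0067$ and $k_m<3+0.1u$. We claim that
$$m\le m(t_1)+0.008u+0.075s .$$
Indeed, whenever this fails, Lemma 3.9 gives $m'\le(3+0.1u)(0.025-0.0013u)_+\le0.075$.

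Since $m(t_1)>0.89$, the quantity $\ln m^3$ gains at most $0.027u+0.26s$. The other factors of $J/O$ change as follows:

- $\ln\frac{115-V}{V+12}$ loses at least $0.031u$;
- $\ln\frac O{V+12}$ loses at most $4\beta_n(50)s\le0.27s$;
- $\ln h$ loses at least $0.65s$, as long as $h\ge0.025$.

So $J/O<1$ until $h\le0.025$. This last inequality then persists, and (3.6) applies. ∎

### 3.4 The downstroke

**Lemma 3.11.** *If the solution is admissible up to $t_0$ and $V(t_0)=2$, then $h>0.01$ up to $t_0$.*

*Proof.* Otherwise $h$ has an interior minimum $h(t_2)\le0.01$. There $h=h_\infty(V)$ and $h''\ge0$, so $V(t_2)\ge43$ and $V'(t_2)\le0$.

Maximize $V(t_2-s)-50s^2$ over $s\ge0$. At the maximum,
$$V\ge43+50s^2,\qquad V'=-100s,\qquad V''\le100.$$
Hence $s\le1.2$ and $-F\le50+100s$.

But $h'/h\ge-1$ gives $h\le0.01e^s$, and then $g_K\ge3.23$ by (2.2). So $O\ge187+176s^2$, while $J\le1.2e^s(72-50s^2)\le119$. Thus $-F\ge68+176s^2>50+100s$, a contradiction. ∎

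Let $h_*(V)=h_\infty O_\infty/J_\infty$. This function exceeds $1.2$ on $[2,4]$. It then decreases to its minimum $0.159\ldots$ on $[2,50]$, attained near $36$.

Table 2 gives a lower bound $\underline h_*$ for it on intervals $[a,b]$, and a number $\bar h\ge1.07-n_\infty(a)$. It also gives an upper bound for
$$\bar\phi=\alpha_h(a)/\bar h-k_h(a)+k_n(b)\ln_+(\bar h/\underline h_*).$$

**Table 2.**

| $[a,b]$ | 2–10 | 10–15 | 15–20 | 20–25 | 25–30 | 30–34 | 34–40 | 40–50 |
|---|---|---|---|---|---|---|---|---|
| $\underline h_*$ | 0.8 | 0.47 | 0.298 | 0.21 | 0.17 | 0.158 | 0.158 | 0.158 |
| $\bar h$ | 0.722 | 0.595 | 0.52 | 0.451 | 0.392 | 0.341 | 0.307 | 0.264 |
| $\bar\phi$ | −0.03 | −0.03 | −0.009 | −0.019 | −0.08 | −0.2 | −0.3 | −0.46 |

Comparing $\underline h_*$ with $h_\infty(a)$, we obtain
$$O_\infty\ge1.5J_\infty\ \text{ on }[2,50],\qquad O_\infty\ge7J_\infty\ \text{ on }[34,50].\tag{3.7}$$

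**Lemma 3.12.** *In the situation of Lemma 3.11, suppose that $V'=V''=0$ at some time in $[t_\downarrow,t_0]$. Then $V'''>0$ at that time.*

*Proof.* Here $J=O$ and $V'''=-\kappa F'$. Put $\mu=m/m_\infty$, $s=O/J_\infty=\mu^3h/h_\infty$ and $\omega=U/O$. By (2.1) we must show that
$$T:=\nu+\Big(\frac{\alpha_h}h-k_h\Big)+N<0,$$
where
$$\nu=-3k_m\Big(1-\frac1\mu\Big),\qquad N=4\omega k_n\Big(1-\frac{n_\infty}n\Big).$$
There are two possibilities for $n$.

- If $n<n_\infty$, then $N<0$. Also $n\ge0.48$ by Lemma 3.9, so $s>1$ by (E7).
- If $n\ge n_\infty$, then $s\ge1.5$ by (3.7). Also $N\le4\omega\beta_n\le0.3k_m$, because $\omega\le1.53$ for $V\le V_L$ and $\omega\le1$ otherwise.

*Case $h\ge h_\infty$.* Fix $V$. The derivative of $\ln(O/O_\infty)-N/k_n$ with respect to $\ln U$ is $\omega(4\omega-3)(1-n_\infty/n)$. Moreover $\omega\ge3/4$ for all $n\ge\min(0.48,n_\infty)$. Hence
$$N\le k_n\ln(O/O_\infty)=k_n\ln(\mu^3h/h_*).$$
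It follows that
$$T\le\nu+3k_n\ln\mu+\phi(h),\qquad\phi(h)=\alpha_h/h-k_h+k_n\ln(h/h_*).$$
The function $\phi$ is convex in $\ln h$. So for $h\le\bar h$,
$$\phi(h)\le\max\big(\bar\phi,\,-k_n\ln(O_\infty/J_\infty)\big).$$
If instead $h>\bar h$, then $n<n_\infty$ by (2.2), and $T\le\nu+\bar\phi$.

For $\mu\ge1$ we have $\nu+3k_n\ln\mu\le0$, since $\mu\le15$ and $k_m>4k_n$. So $T<0$.

For $\mu<1$, Lemma 3.9 gives $V\ge34$ and $\nu\le0.105k_m$. This is less than $0.25$ on $[34,40]$ and less than $0.32$ on $[40,50]$. By Table 2 and (3.7), again $T<0$.

*Case $0.02\le h<h_\infty$.* Here $\mu>1$ and $V<35$, so $k_h\le0.32k_m$. By (E1), $\alpha_h/h\le0.84k_m$, which gives $T<0$ for $\mu\ge1.65$.

For $\mu\le1.65$, write $\alpha_h/h=k_h\mu^3/s$. If $n<n_\infty$, use
$$k_h(\mu^3-1)\le2.9\,k_m(1-1/\mu).$$
If $n\ge n_\infty$, then $\mu^3\ge1.5$ and
$$T/k_m\le-3(1-1/\mu)+0.32(\mu^3/1.5-1)+0.3 .$$
The right side is convex, and negative at both $\mu^3=1.5$ and $\mu=1.65$.

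*Case $h<\min(0.02,h_\infty)$.* By (2.2), $g_K\ge4.04$.

If $V\le10$, then $J\ge53$, so $m\ge0.58$ and $\mu\ge3.6$. By Lemma 3.11 and (E1),
$$T\le(-2.16+1.67+0.3)k_m<0.$$

If $V\ge10$, then $J\ge88.7$. Fix $V$, $n$ and $J$, and let $h$ vary with $m$. Then $T$ is a convex function of $m$. At the smaller value of $m$ where $h=h_\infty$, we have $\mu>1$, and $T<0$ by the computation of the first case.

At $m=1$ we have $\alpha_h/h=120(115-V)\alpha_h/J\le2.63\beta_m$, and so
$$T\le-0.37\beta_m-k_h+4.02\beta_n .$$
This is negative, by monotonicity on each of $[10,25]$ and $[25,50]$. ∎

### 3.5 The recovery

For $-12\le V\le2$ put $z=2-V$, $x=V+12$, $\ell=0.3(V_L-V)$ and
$$p=\tfrac12\sqrt z,\qquad\Pi(V)=\min(p,\,z^{2/3}).$$

**Lemma 3.13.** *Let the solution be admissible up to $t_0$, with $V(t_0)=2$ and $V'(t_0)<0$. Suppose that $-12\le V\le2$ and $V'\le\Pi(V)$ on $[t_0,t_*)$. Then $V<2$ and $V'<\Pi(V)$ on $(t_0,t_*)$.*

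*Proof.* Consider the first time at which the conclusion fails. By Lemma 2.1, one of the following holds at that time:
$$z\ge\tfrac1{64},\qquad V'=p,\qquad p\le F\le p+\tfrac1{16},\qquad F'\ge-\tfrac18;\tag{3.8}$$
$$z\le\tfrac1{64},\qquad 0\le V'\le p,\qquad V'\le F\le V'+\tfrac1{12},\qquad F'\ge-\tfrac5{18}.\tag{3.9}$$
At $z=0$ that lemma does not apply. There, however, the constraints $V'\le z^{2/3}$ and $V\le2$ force $V'=V''=0$ and $V'''\le0$, so (3.9) still holds. We contradict the lower bounds on $F'$.

**Step 1: a bound for $\nu$.** We claim that
$$\nu\le\bar\nu:=(0.354-0.0042V)p+0.014 .$$
At $t_0$ we have $\nu\le0$. Indeed, $F_{60}(t_p)\ge0$ forces $m(t_p)>m_\infty(2)$, and $V\ge2$ on $[t_p,t_0]$.

Differentiation gives
$$\nu'=k_m\Big(\frac{3m_\infty'}{m_\infty}V'-\nu\Big)+\nu\Big(\frac{\alpha_m'}{\alpha_m}V'-\frac\nu3\Big).$$
On $[-12,2]$ we have $\alpha_m'/\alpha_m\le0.076$ and
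$$3m_\infty'/m_\infty\le0.354-0.0042V\qquad[\text{tightest near }0,\text{ where the left side is }0.3537].$$
So $\nu'\le-0.014k_m$ when $\nu=\bar\nu$. On the other hand, $V'\le p$ gives $d\bar\nu/dt\ge-0.0432-0.0016z$. Since $k_m\ge3.83+0.18z$, the claim follows.

Let $j=120m^3(115-V)$. When $\nu=\bar\nu$, we have $m=m_\infty/(1+\bar\nu/3k_m)$, and so
$$j\le\hat\jmath(V):=1.924\,e^{0.345V+0.031V_+}.$$
To see this, bound the concave function $\ln\big(120m_\infty^3(115-V)\big)$ by its tangent at $0$, and use $\bar\nu/k_m\ge0.0625\,(1-V_+/2)$.

**Step 2: the case $h\le0.025$.** Here $g_K\ge3.68$, and $h>0.01$ by Lemma 3.11. If $m\ge4.3m_\infty$, then $\nu+\alpha_h/h\le-2.4$. The middle term of (2.1) is at most $0.6U\le0.6(J+\ell)$.

For $V\ge-8$ we have $J\ge3.68x-\ell\ge9.1$. This forces $m\ge4.3m_\infty$, and so $F'<-1$.

For $V\le-8$ we have $V'\ge1.58$. Also $J(\nu+\alpha_h/h+0.6)\le1.7$, because $m\le4.3m_\infty$ implies $j\le10.4$. Hence
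$$F'\le1.7+0.6\cdot6.78-3.98\cdot1.58<-0.5.$$

**Step 3: reduction for $h\ge0.025$.** Regard $n=(U/36x)^{1/4}$ as a function of $U$, and put
$$\Psi(U)=U\Big(4k_n-\frac{4\alpha_n}n-\frac{V'}x\Big),\qquad\Psi'(U)=4k_n-\frac{3\alpha_n}n-\frac{V'}x .$$
The function $\Psi$ is convex, and $\Psi'\le0.75$. By (2.1),
$$F'\le j\big[\alpha_h+h(\nu-k_h-V'/127)\big]-0.3V'+\Psi(\ell-F+jh).$$
Fix $V,V',F,h$, and regard the right side as a function of $m$. As long as $\nu\le\bar\nu<0.78$, its derivative is at most
$$(j/m)\big[3\alpha_h-h(3k_m-3.5)\big]<0.$$
We may therefore lower $m$ until $\nu=\bar\nu$. This lowers $n$, so $h+n\le1.07$ is preserved.

Now $J=jh\le0.77\hat\jmath$. This is clear if $h\le0.77$. Otherwise $n<0.3$, and
$$J\le0.2916x-\ell+p+\tfrac1{12}\le0.77\hat\jmath .\tag{3.10}$$
The second inequality holds on $[-12,2]$, as one sees from the tangents of $p$ and $\hat\jmath$ at $0$.

We conclude that for some $J\in[0,0.77\hat\jmath]$,
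$$F'\le\Gamma:=\hat\jmath\alpha_h+J(\bar\nu-k_h-V'/127)-0.3V'+\Psi(U),\qquad U=\ell-F+J.\tag{3.11}$$

**Step 4: the two ends.** In case (3.9) we have $0\le J\le3.143$ and $2.43\le U-J\le2.585$. Moreover
$$\Gamma\le0.259-0.084J+4U\big(0.1872-0.0652\,(503.28/U)^{1/4}\big).$$
This convex function is below $-0.289<-5/18$ at all four corners. So from now on (3.8) holds.

For $V\le-8$ we have $U\le5.01$ and
$$\Psi/U\le0.696-0.179x^{1/4}-1.58/x\le0.048 .$$
Thus $\Gamma\le0.08-0.474+0.241<-1/8$.

**Step 5: reduction to one variable on $[-8,2]$.** Use $U\ge\ell-p-1/16$. On each unit interval, evaluate $4k_n-3\alpha_n/n$ at the right end and $p/x$ at the left end. This gives:

- $\Psi'>0$ on $[-8,0]$;
- $\Psi'\ge-0.02$ on $[0,1]$;
- $\Psi'>0$ on $[0,2]$, provided $n\ge0.3$.

For $V\le1$ we have $\bar\nu-k_h-p/127>0.06$, so $\Gamma$ increases with $J$.

For $1\le V\le2$ we use the convexity of $\Gamma$ in $J$. At $J=0$ we have $U\ge2.3$ and $n\le0.268$, so $\Gamma\le0.259-0.41<-1/8$.

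It remains to treat $J=0.77\hat\jmath$. Then $n\ge0.3$ by (3.10), so $\Psi$ increases with $U$. Also
$$U\le\bar U:=\ell-p+0.77\hat\jmath,$$
and $\bar U$ is convex in $V$. Let $u(V)$ interpolate $\bar U$ linearly between the integers. Then
$$\Gamma\le\Theta(V):=\hat\jmath\,W-0.3p+4k_nu-4\alpha_n\,(36x)^{1/4}u^{3/4}-up/x,$$
where $W=\alpha_h+0.77(\bar\nu-k_h-p/127)$.

**Table 3.**

| $V$ | −8 | −7 | −6 | −5 | −4 | −3 | −2 | −1 | 0 | 1 | 2 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $u\approx$ | 4.092 | 3.912 | 3.752 | 3.621 | 3.528 | 3.488 | 3.523 | 3.663 | 3.954 | 4.537 | 5.722 |
| $-\Theta\ge$ | 0.60 | 0.36 | 0.25 | 0.20 | 0.181 | 0.175 | 0.172 | 0.171 | 0.179 | 0.201 | 0.369 |

**Step 6: between the integers.** We bound $\Theta''$ from below on the unit intervals in $[-8,1]$. There $u\le4.54$ and $-0.19\le u'\le0.59$. The term $-0.3p$ is convex.

The function $(36x)^{1/4}u^{3/4}$ is concave and at most $15$, and its derivative is at most $2.2$. Also $\alpha_n'\le0.0036$, $\alpha_n''\le1/6000$, $0\le k_n'\le0.0021$ and $k_n''\ge0$. So the third and fourth terms of $\Theta$ together contribute at least $-0.08$.

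For $\hat\jmath W$ and $up/x$, the product rule gives:

| interval | $\hat\jmath\le$ | $W\ge$ | $W'\ge$ | $W''\ge$ | $(\hat\jmath W)''\ge$ | $(up/x)''\le$ |
|---|---|---|---|---|---|---|
| $[-2,1]$ | 2.81 | 0.11 | −0.078 | −0.035 | −0.23 | 0.04 |
| $[-6,-2]$ | 0.97 | 0 | −0.05 | −0.005 | −0.04 | 0.14 |
| $[-8,-6]$ | 0.25 | 0 | −0.05 | −0.005 | −0.01 | 0.33 |

Hence $\Theta''\ge-0.36$ on $[-6,1]$, and there
$$\Theta\le-0.171+0.36/8<-1/8.$$
On $[-8,-6]$ we get $\Theta\le-0.25+0.42/8<-1/8$.

On $[1,2]$, the coefficient of $p$ in $\Theta$ is convex in $V$ and at most $0.36-0.26z$. So the terms containing $p$ sum to less than $0.09$. The remaining terms sum to at most $-0.246$ at $V=1$ and $-0.369$ at $V=2$. Their second derivative is at least $-0.36$, by the same computation with $u'\le1.19$. Their sum is therefore at most $-0.24$, and $\Theta\le-0.15$.

In all cases $F'<-1/8$, contradicting (3.8). ∎

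### 3.6 Proof of Theorem 1.1

Let $\mathcal N$ be the set of $\kappa\ge\kappa_1$ for which there are times $t_\uparrow<t_\downarrow<t_0<t_*$ such that:

- **(N1)** $50<V<115$ on $(t_\uparrow,t_\downarrow)$, and $V(t_\downarrow)=50$;
- **(N2)** $V'<0$ on $[t_\downarrow,t_0]$, and $V(t_0)=2$;
- **(N3)** $-12<V<2$ and $V'<\Pi(V)$ on $(t_0,t_*)$, and $V(t_*)=-12$.

We have $F>0$ at $V=-12$ and $F<0$ at $V=115$. So a solution cannot reach either level from inside $(-12,115)$ with $V'=0$. In particular $V'(t_*)<0$, and $\mathcal N$ is open in $[\kappa_1,\infty)$.

The set $\mathcal N$ contains $\kappa_1$ by Lemma 3.8, and it is bounded by Lemma 3.1. Hence $\kappa^*=\sup\mathcal N$ satisfies $\kappa^*>\kappa_1$ and $\kappa^*\notin\mathcal N$.

Choose a sequence in $\mathcal N$ tending to $\kappa^*$, along which $t_\downarrow,t_0,t_*$ converge, possibly to $+\infty$. Denote the limits by the same symbols. The solution for $\kappa^*$ rises, and it satisfies the non-strict forms of (N1)–(N3) on the limiting intervals. We show that the strict forms hold.

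1. *The time $t_\downarrow$ is finite.* Otherwise $h\le0.025$ eventually, and (3.6) contradicts Lemma 2.2.
2. *Condition (N1) holds.* We have seen that $V$ cannot touch $115$. By Lemma 3.10 it cannot touch $50$.
3. *The time $t_0$ is finite.* Otherwise $V$ decreases to a limit in $[2,50]$, and $F$ tends to $J_\infty-O_\infty$. This is negative by (3.7), again contradicting Lemma 2.2.
4. *Condition (N2) holds.* At a zero of $V'$ in $[t_\downarrow,t_0]$ we would have $V''=0$ and $V'''\le0$. This is true also at the endpoints, where $V$ crosses the levels $50$ and $2$ from above. Lemma 3.12 excludes such a zero.
5. *The inequalities in (N3) hold.* This follows from Lemma 3.13 and the fact that $V$ cannot touch $-12$.

If $t_*$ were finite, we would have $\kappa^*\in\mathcal N$. So $t_*=\infty$, and $-12<V<2$ for all $t>t_0$. By Lemma 3.2 the solution tends to rest. It is the required homoclinic orbit, and its shape is given by Corollary 3.6 and (N1)–(N3). ∎

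## 4 Concluding remarks

The proof controls the spike through the clock $X$ and the recovery through a single inequality in $V$. It never needs to locate the orbit accurately. Several questions remain open.

1. *Other temperatures.* A change of temperature amounts to a change of the membrane capacitance. Our constants are chosen for 6.3 °C. They do not cover 18.5 °C, the temperature of the propagation computation in [8].
2. *The slow pulse.* Computations indicate a second pulse of small amplitude [3]. It lies outside the class of rising solutions.
3. *Uniqueness and stability.* The shooting argument gives neither.
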